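\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the generalized Zakharov-Kuznetsov equation]{Finite time blow-up for the 2D supercritical generalized Zakharov-Kuznetsov equation}
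\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $u_t+\p_x\Delta u+\p_x(u^{k+1})=0$ in the plane. For every integer $k\geq5$ we construct smooth solutions of finite mass and energy that blow up in finite time. The blow-up set can be any nonempty compact subset of a smooth graph $x=h(y)$, and the energy can be any real number. As a consequence, the gradient condition in the global existence criterion of Farah, Linares, and Pastor cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the formation of singularities in the initial-value problem (IVP) for the focusing generalized Zakharov-Kuznetsov (gZK) equation
\begin{equation}\label{gzk}
\begin{cases}
u_t+\p_x\Delta u+\p_x(u^{k+1})=0,\qquad (x,y)\in\R^2,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $u$ is real-valued and $k$ is a positive integer. The quadratic equation goes back to the work of Zakharov and Kuznetsov \cite{ZK} on magnetized plasmas. Solutions that do not depend on $y$ solve the generalized Korteweg-de Vries (gKdV) equation
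\begin{equation}\label{gkdv}
u_t+u_{xxx}+\p_x(u^{k+1})=0.
\end{equation}

The flow of \eqref{gzk} preserves the mass and the energy,
\[
M(u)=\int u^2\,dxdy,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac{u^{k+2}}{k+2}\Big)dxdy.
\]
It also commutes with the scaling $u\mapsto\lambda^{2/k}u(\lambda^3t,\lambda x,\lambda y)$, which leaves the $\dot H^{s_k}$ norm unchanged for $s_k=1-2/k$. The equation is therefore $L^2$-critical for $k=2$ and $L^2$-supercritical for $k\geq3$.

In the supercritical range the local theory is well understood. It was developed by Linares and Pastor \cite{LP}, Farah, Linares, and Pastor \cite{FLP}, and Ribaud and Vento \cite{RV}, and Gr\"unrock \cite{Gr} reached the index $s_k$ for all $k\geq3$. In particular, an $H^1$ solution can be continued as long as $\|\nabla u(t)\|_{L^2}$ stays bounded. The following sufficient condition for this is known.

\begin{theorem}[\cite{FLP}]\label{known}
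Let $k\geq3$ and let $Q$ be the positive radial solution of $\Delta Q-Q+Q^{k+1}=0$ in $H^1(\R^2)$. The solution with datum $u_0\in H^1(\R^2)$ is global provided that
\begin{equation}\label{ME}
E(u_0)\geq0,\qquad E(u_0)^{s_k}M(u_0)^{1-s_k}<E(Q)^{s_k}M(Q)^{1-s_k},
\end{equation}
and
\begin{equation}\label{MG}
\|\nabla u_0\|_{L^2}^{s_k}\|u_0\|_{L^2}^{1-s_k}<\|\nabla Q\|_{L^2}^{s_k}\|Q\|_{L^2}^{1-s_k}.
\end{equation}
\end{theorem}

This leaves a basic question: can an $H^1$ solution fail to be global? Equations of KdV type have no variance identity that would answer it. For $k=2$, Farah, Holmer, Roudenko, and Yang \cite{FHRY} proved blow-up in finite or infinite time for negative energy and mass slightly above $M(Q)$. Finite time blow-up near the soliton was then obtained by Bozgan, Ghoul, Masmoudi, and Yang \cite{BGMY} and by Chen, Lan, and Yuan \cite{CLY}; see also \cite{Bo}. These results depend on the criticality of the power. In the supercritical case, finite time blow-up was conjectured by Klein, Roudenko, and Stoilov \cite{KRS} on the basis of simulations. As far as we know, it has not been proved for any $k\geq3$.

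We prove it for every $k\geq5$. It is convenient to place the singularity at $t=0$.

\begin{theorem}\label{main}
Let $k\geq5$. Let $h\in C^\infty(\R)$, let $K\subset\R$ be compact and nonempty, and let $E_0\in\R$. Put $\Sigma=\{(h(y),y):y\in K\}$. There exist $t_0>0$ and a solution $u\in C([-t_0,0);H^\infty(\R^2))$ of the gZK equation, with $E(u)=E_0$, that has the following properties as $t\uparrow0$.
\begin{itemize}
\item[(i)] The solution blows up, with
\[
\|u(t)\|_{L^\infty}\approx|t|^{-\frac{2}{3k}},\qquad
\|\nabla u(t)\|_{L^2}=|t|^{-\frac{k+4}{6k}+o(1)}.
\]
\item[(ii)] The blow-up set is exactly $\Sigma$. More precisely, $u(t)$ converges in $C^\infty_{\rm loc}(\R^2\setminus\Sigma)$, while for $\lambda=(3|t|)^{1/3}$ and $\sigma=(1+h'^2)^{1/3}$,
\[
\lambda^{2/k}u\big(t,h(y)-\sigma(y)\lambda z,y\big)\longrightarrow\sigma(y)^{1/k}V(z)
\]
uniformly for $y\in K$ and bounded $z$. Here $V\not\equiv0$ is the function given by Theorem \ref{profile} below.
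\end{itemize}
\end{theorem}

Taking $E_0=0$ and rescaling, we see that Theorem \ref{known} needs its last hypothesis.

\begin{corollary}
For every $k\geq5$ there are data $u_0\in H^\infty(\R^2)$ of arbitrarily small mass that satisfy \eqref{ME} and whose solutions blow up in finite time.
\end{corollary}

Our solutions are one-dimensional to leading order. On each line $y=\mathrm{const}$ they follow a self-similar solution of \eqref{gkdv} that would blow up at a time $T(y)\geq0$. We choose $T$ to vanish exactly on $K$, and to infinite order. Then $y$-derivatives of the concentration scale cost almost nothing, whereas an $x$-derivative costs the inverse of that scale. This lets us correct the ansatz to all orders. The remaining error is $O(|t|^M)$ for every $M$, and an energy estimate backward in time removes it. No information on the stability of the profile is needed.

The construction starts from the following fact about an ordinary differential equation.

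\begin{theorem}\label{profile}
Let $k\geq5$. The equation
\begin{equation}\label{ode}
V'''+(V^{k+1})'=zV'+\frac2kV
\end{equation}
has a real solution $V\not\equiv0$ on $\R$ such that $|V^{(j)}(z)|\leq C_j(1+|z|)^{-2/k-j}$ for all $j\geq0$.
\end{theorem}

Self-similar solutions of \eqref{gkdv} were first constructed by Bona and Weissler \cite{BW}. Koch \cite{Ko} found profiles of finite energy for real $k$ slightly larger than $4$, and Lan \cite{La} used them to obtain stable $H^1$ blow-up for gKdV in that range. Since we need integer powers, we include a proof of Theorem \ref{profile}, by shooting.

Several ideas in the proof of Theorem \ref{main} come from other equations. Singularities modelled on a lower-dimensional one were built by Rapha\"el \cite{Ra} for the Schr\"odinger equation and by Merle, Rapha\"el, and Szeftel \cite{MRS} for the heat equation. Cazenave, Martel, and Zhao \cite{CMZ} prescribed the blow-up set for the wave equation by combining a flat blow-up time, a high order ansatz, and backward energy estimates. Their ansatz is based on an explicit solution of an equation in time alone. Here each correction requires inverting the linearization at a profile that is not explicit, and resonances occur. The final compactness argument goes back to Merle \cite{Me}.

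\begin{remark}
We do not cover $k=3$ and $k=4$. For these powers \eqref{gkdv} is not $L^2$-supercritical, and the monotonicity behind Theorem \ref{profile} is lost. We also make no claim of stability. Our solutions are strongly anisotropic, unlike the regime conjectured in \cite{KRS}.
\end{remark}

Section \ref{prelim} contains the notation and the linear tools. Theorem \ref{profile} is proved in Section \ref{secprofile}. In Section \ref{secapprox} we build the approximate solution, and in Section \ref{secexact} we deduce Theorem \ref{main}.

\section{Notation and Preliminaries}\label{prelim}

We write $A\lesssim B$ when $A\leq CB$, and $A\approx B$ when also $B\lesssim A$. From now on $k\geq5$ and
\[
p=k+1,\qquad \alpha=\frac2k\in\Big(0,\frac12\Big),\qquad f(u)=u^p,\qquad F(u)=\frac{u^{p+1}}{p+1}.
\]
For $\mu\in\R$, the class $S^\mu$ consists of the smooth functions of $z$ with $|\Phi^{(j)}(z)|\leq C_j(1+|z|)^{\mu-j}$ for all $j$. We use it on $\R$ and on half-lines, and we call its elements symbols.

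We need one lemma for each end of the real line.

\begin{lemma}\label{left}
For each $M\geq1$ there is $N_0$ with the following property. Let $\beta\in\mathbb C$, $|\beta|\leq M$, and $N\geq N_0$. Assume that, as $z\to-\infty$, $G=O(|z|^{-N})$ and $\Psi(z,\Phi)$ is smooth with $\Psi(z,0)=0$ and $|\p_\Phi\Psi|\lesssim|z|^{-2}$ for $|\Phi|\leq|z|^{-1}$. Then
\begin{equation}\label{lefteq}
z\Phi'-\Phi'''-\big(\Psi(z,\Phi)\big)'-\beta\Phi=G
\end{equation}
has exactly one solution near $-\infty$ such that $\Phi^{(j)}=O(|z|^{j/2-N})$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Put $W=\Phi''+\Psi-z\Phi$, so that $W'=-(1+\beta)\Phi-G$. Let
\[
\xi=\big(|z|^{1/2}(\Phi+W/z),\ \Phi',\ |z|^{-1/2}W\big).
\]
Then $\Phi=|z|^{-1/2}(\xi_1+\xi_3)$, and \eqref{lefteq} becomes
\[
\xi'=|z|^{1/2}(\xi_2,-\xi_1,0)+O(|z|^{-1})\xi-(0,\Psi,0)+O(|z|^{-1/2}|G|).
\]
The term $O(|z|^{-1})$ is a matrix whose bound depends only on $M$. The first term generates a unitary flow. Duhamel's formula from $-\infty$ thus defines a map with Lipschitz constant $C(M)/N+O(R^{-3/2})$ on bounded sets for the norm $\sup_{z\leq-R}|z|^{N-1/2}|\xi|$. It is a contraction for large $N$ and $R$.
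\end{proof}

Being a fixed point, $\Phi$ inherits continuous or holomorphic dependence on parameters. In our applications $G\in S^{-N}$ and $\Psi$ is a polynomial in $\Phi$ whose coefficients are symbols. Differentiating \eqref{lefteq} then gives $\Phi^{(j)}=O(|z|^{j/2-N})$ for every $j$.

\begin{lemma}\label{right}
Let $b$ be real and bounded. If $P$ has polynomial growth and $-P''+(z-b)P=O(z^\mu)$ as $z\to+\infty$, then $P=O(z^{\mu-1})$.
\end{lemma}

\begin{proof}
On $[R,\infty)$, with $R$ large, compare the real and imaginary parts of $P$ with $\pm(Cz^{\mu-1}+\eta e^z)$ by the maximum principle. Then let $\eta\to0$.
\end{proof}

Given a real $a\in S^{-2}$ on $\R$, define
\[
\cA\Phi=z\Phi'-\Phi'''-(a\Phi)'.
\]
The next result replaces a spectral analysis of this operator.

\begin{proposition}\label{resolvent}
Let $\beta_0\in\R$, $\mu=\beta_0+\frac12$, and $G\in S^\mu$. For $\beta$ in a punctured complex neighborhood of $\beta_0$ there is a solution $\Phi_\beta\in S^\mu$ of $(\cA-\beta)\Phi_\beta=G$ on $\R$. For some integer $n$, the function $(\beta-\beta_0)^n\Phi_\beta$ is holomorphic in $\beta$ and bounded in $S^\mu$.
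\end{proposition}

\begin{proof}
Fix $M>|\beta_0|+\|a'\|_{L^\infty}+2$ and let $|\beta|<M$. Everything constructed below is holomorphic in $\beta$, with locally uniform bounds.

\emph{Step 1: approximate solutions on $\pm z\geq1$.} If $g\in S^\nu$ and $\nu\neq\operatorname{Re}\beta$, then $(z\p_z-\beta)\Phi=g$ has the solution
\[
\Phi(z)=|z|^\beta\int_{z_*}^z|\zeta|^{-\beta}g(\zeta)\frac{d\zeta}{\zeta}\in S^\nu.
\]
Here $z_*=\pm1$ if $\nu>\operatorname{Re}\beta$, and $z_*=\pm\infty$ otherwise. The operator $\cA-z\p_z$ maps $S^\nu$ to $S^{\nu-3}$. By iteration we obtain, for any $J$:
\begin{itemize}
\item for $\beta$ near $\beta_0$, a function $\Phi\in S^\mu$ with $(\cA-\beta)\Phi-G\in S^{\mu-3J}$;
\item for $|\beta|<M$, a function $\Phi\in|z|^\beta+S^{\operatorname{Re}\beta-3}$ with $(\cA-\beta)\Phi\in S^{\operatorname{Re}\beta-3J}$.
\end{itemize}

\emph{Step 2: exact solutions on the left.} Lemma \ref{left} with $\Psi=a\Phi$ removes these errors. By uniqueness the result does not depend on $J$ once $J$ is large, so it is a symbol. We get a solution $\Phi^G_-\in S^\mu$ of the inhomogeneous equation and a homogeneous solution $\Phi_-\in|z|^\beta+S^{\operatorname{Re}\beta-3}$.

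\emph{Step 3: exact solutions on the right.} With $P=\Phi'$, the equation $(\cA-\beta)\Phi=g$ reads
\begin{equation}\label{Peq}
-P''+(z-a)P=(\beta+a')\Phi+g.
\end{equation}
Take $N>8M$, $R$ large, $g=O(z^{-N})$, and a number $P_0$. Given $\Phi=O(z^{-N})$, let $P$ be the bounded solution of \eqref{Peq} on $[R,\infty)$ with $P(R)=P_0$. The barrier $z^{-N-1}$ shows that $\Phi\mapsto-\int_z^\infty P$ has Lipschitz constant at most $4M/N$ for the norm $\sup_{z\geq R} z^N|\Phi|$. So it has a fixed point.

This removes the errors of Step 1 and gives a solution $\Phi_+^G=O(z^\mu)$ and a homogeneous solution $\Phi^1_+\sim z^\beta$. The choice $g=0$, $P_0=1$ gives a second, independent, homogeneous solution $\Phi_+^2=O(z^{-N})$. All three are symbols of the indicated orders. To see this, differentiate \eqref{Peq} repeatedly and apply Lemma \ref{right} to each derivative in turn.

\emph{Step 4: matching.} These solutions extend to $\R$, since the equation is linear. Let $\mathcal W(\beta)$ be the Wronskian of $\Phi_-,\Phi_+^1,\Phi_+^2$ at $z=0$. Suppose that it vanishes at a real $\beta\in(-M,-1-\|a'\|_{L^\infty})$. Then there is a real $\Phi\not\equiv0$ in $S^\beta$ on $\R$ with $(\cA-\beta)\Phi=0$. This is impossible, because
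\[
\int\Phi\,(\cA-\beta)\Phi=-\int\Big(\beta+\frac12+\frac{a'}2\Big)\Phi^2>0.
\]
Hence the zeros of $\mathcal W$ are isolated and of finite order. Finally, solve
\[
\Phi_-^G+c_0\Phi_-=\Phi_+^G+c_1\Phi_+^1+c_2\Phi_+^2
\]
by Cramer's rule, and let $\Phi_\beta$ be the common value.
\end{proof}

\section{The profile: Proof of Theorem \ref{profile}}\label{secprofile}

For a solution $V$ of \eqref{ode} set
\[
W=V''+f(V)-zV,\qquad H=\frac12V'^2+F(V)-\frac z2V^2-WV.
\]
Then
\begin{equation}\label{sys}
V''=zV-f(V)+W,\qquad W'=-(1-\alpha)V,\qquad H'=\Big(\frac12-\alpha\Big)V^2.
\end{equation}
Because $k>4$, $H$ increases strictly along nontrivial solutions. At a zero of $V$ we have $H=V'^2/2$. Thus $V$ has no zero where $H<0$, and its zeros are simple where $H>0$.

We shoot from $-\infty$. For $\kappa\geq0$, the equation $U'''+\kappa f(U)'=zU'+\alpha U$ has a formal solution
\[
|z|^{-\alpha}\Big(1+\sum_{j\geq1}c_j(\kappa)|z|^{-3j}\Big),\qquad z\to-\infty,
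\]
with polynomial coefficients $c_j$. Let $U^0$ be a long partial sum. Apply Lemma \ref{left} with $\beta=-\alpha$ and $\Psi=\kappa(f(U^0+\Phi)-f(U^0))$. This gives a solution $U_\kappa$, continuous in $\kappa$, that does not depend on the length of the sum. So $U_\kappa$ has the above expansion and lies in $S^{-\alpha}$ near $-\infty$. By uniqueness,
\begin{equation}\label{U0}
U_0(z)=\frac1{\Gamma(\alpha)}\int_0^\infty\zeta^{\alpha-1}e^{z\zeta-\zeta^3/3}\,d\zeta.
\end{equation}
For $c>0$, the function $V_c=cU_{c^k}$ solves \eqref{ode}. We continue it to its maximal interval of existence. Our task is to find $c$ for which $V_c$ is global and bounded, since this is enough.

\begin{lemma}\label{symbol}
A solution of \eqref{ode} that is bounded on $[1,\infty)$ belongs to $S^{-\alpha}$ there.
\end{lemma}

\begin{proof}
By \eqref{sys}, all derivatives of $V$ have polynomial growth. Suppose $V=O(z^\mu)$ with $\mu\leq0$. Differentiate \eqref{ode} $j-1$ times and argue by induction on $j\geq1$. We get $-V^{(j+2)}+(z-f'(V))V^{(j)}=O(z^{\mu-j+1})$, so $V^{(j)}=O(z^{\mu-j})$ by Lemma \ref{right}. Thus $V\in S^\mu$.

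The case $\mu=0$ yields $(z^\alpha V)'=z^{\alpha-1}(V'''+f(V)')=O(z^{\alpha-2})$. Hence $V=O(z^{-\alpha})$, and we may take $\mu=-\alpha$.
\end{proof}

When $p$ is even we use the open set of states
\[
\cC=\{V<0,\ V'<0,\ V''<0,\ f'(V)<z\}.
\]
It is forward invariant, because
\begin{equation}\label{third}
V'''=(z-f'(V))V'+\alpha V.
\end{equation}

\begin{lemma}\label{basic}
The following hold for $V=V_c$.
\begin{itemize}
\item[(i)] If $p$ is odd, $V$ is global.
\item[(ii)] If $p$ is even and $V$ never enters $\cC$, then $V$ is global. If in addition $V<0$ near $+\infty$, then $V$ is bounded.
\item[(iii)] If $H$ never becomes positive, $V$ is global and bounded.
\end{itemize}
\end{lemma}

\begin{proof}
Work on a bounded interval, and assume that $p$ is odd or that $V$ is bounded below. Put $\Theta=1+|H|+|W|^{(p+1)/p}$. The definition of $H$ gives $V'^2+|V|^{p+1}\lesssim\Theta$, and \eqref{sys} gives $|\Theta'|\lesssim\Theta$. So $V$ does not blow up. This proves (i).

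Let $p$ be even, and suppose $V$ is unbounded below on a bounded interval. There are points where $V'<0$ and $V$ takes a new minimum of arbitrarily large modulus. At such points $W\lesssim1+|V|$, so $V''<0$ and $V$ is in $\cC$. This proves the first part of (ii).

Now let $V<0$ on a half-line contained in $z>0$, without entering $\cC$. By \eqref{third}, $V'\leq0$ forces $V''>0$ there. If $V'<0$ throughout, then $V'''$ is bounded above by a negative constant, which contradicts $V''>0$. So $V'$ becomes positive, and it cannot vanish again. Thus $V$ is bounded.

In case (iii) we have $H<0$, so $V$ is positive and global. Moreover,
\[
-H(z)\geq\Big(\frac12-\alpha\Big)\int_z^\infty V^2.
\]
Since $H<0$ and $W$ decreases, $V\lesssim z^{1/k}$ and $|V'|\lesssim z^{1/2+1/k}$ for $z\geq1$. The function $\varrho=\sqrt V$ solves
\[
\varrho''=-\frac H{2\varrho^3}+\Big(\frac z4-\frac{pV^k}{2(p+1)}\Big)\varrho.
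\]
Call a point $z\geq1$ high if $V^k\geq z/4$ there. By the bound on $V'$, an interval of length $\approx z_1^{-1/2}$ to the right of a high point $z_1$ contributes $\gtrsim z_1^{-1/2}$ to $\int V^2$. Hence $-H\gtrsim z_1^{-1/2}$ on $(-\infty,z_1]$.

Let $z_1$ be a large high point. On a unit subinterval of $[z_1/2,z_1]$ with no high point we would have
\[
\varrho''\gtrsim z_1^{-1/2}\varrho^{-3}+z_1\varrho\gtrsim z_1^{5/8},
\]
which is incompatible with $0<\varrho\lesssim z_1^{1/(2k)}$. So every such subinterval contains a high point, and $\int_0^\infty V^2\gtrsim z_1^{1/2}$. As this integral is finite, the high points form a bounded set. Beyond them $\varrho$ is convex and lies in $L^4$, so it decreases.
\end{proof}

We next describe $V_c$ for small $c$.

\begin{lemma}\label{small}
Let $Z\in\R$ and $n\geq1$. For $c$ small enough, $V_c$ has at least $n$ zeros in $(Z,\infty)$ if $p$ is odd, and $V_c$ enters $\cC$ if $p$ is even.
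\end{lemma}

\begin{proof}
By \eqref{U0}, $U_0$ and $U_0'$ are positive, and $U_0'/U_0\to\infty$ as $z\to+\infty$. Also $V_c/c\to U_0$ locally as $c\to0$. In view of \eqref{sys}, we can fix $Z_0\geq16$ such that, for small $c$,
\[
V>0,\qquad V'>0,\qquad -V<W<0,\qquad 0<H\lesssim V^2\qquad\text{at }Z_0.
\]
We claim that $V'>\frac12\sqrt z\,V$ beyond $Z_0$ as long as $f'(V)\leq z$. Indeed, while this holds, integrating the equation for $W$ gives $-V\leq W<0$. Then $H>0$ yields
\[
V'^2>zV^2+2WV-2F(V)\geq\frac z2V^2,
\]
which is a stronger bound. So there is a first point $z_1>Z_0$ with $f'(V)=z$, and $z_1\to\infty$ as $c\to0$. On $[Z_0,z_1]$ we have $V(z)\leq V(z_1)e^{-\sqrt{z_1}(z_1-z)/3}$.

Put $\eps=z_1^{-3/2}$, $\tau=\sqrt{z_1}(z-z_1)$, and
\[
V=z_1^{1/k}v,\qquad W=z_1^{1+1/k}\bar W,\qquad H=z_1^{1+2/k}\bar H.
\]
With dots for $\tau$-derivatives,
\[
\ddot v=(1+\eps\tau)v-f(v)+\bar W,\qquad \dot{\bar W}=-\eps(1-\alpha)v,\qquad \dot{\bar H}=\eps\Big(\frac12-\alpha\Big)v^2.
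\]
At $\tau=0$ the exponential bound gives
\begin{equation}\label{state}
|v|=v_0:=p^{-1/k},\qquad v\dot v>0,\qquad |\bar W|\lesssim\eps,\qquad 0<\bar H\lesssim\eps.
\end{equation}

Suppose \eqref{state} holds with $v>0$ at some $\tau=O(|\log\eps|)$. For bounded times after that, $v$ is close to the homoclinic orbit of $\ddot v=v-f(v)$. So $v$ returns to $v_0$ after a bounded time, with $\dot v<0$, $\bar H\approx\eps$, and $|\bar W|\lesssim\eps$. As long as $|v|\leq v_0$ and $|\bar W|\leq\eps^{3/4}$, we then have
\[
\dot v^2=2\bar H+(1+\eps\tau)v^2-2F(v)+2\bar Wv\gtrsim\eps+v^2.
\]
Therefore $v$ decreases from $v_0$ to $-v_0$ in time $O(|\log\eps|)$, and $\int|v|\,d\tau\lesssim1$ on the way. In particular $\bar W$ and $\bar H$ remain $O(\eps)$, and \eqref{state} holds again with $v<0$.

If $p$ is odd, the equation is invariant under $V\mapsto-V$, and we repeat this $n$ times. If $p$ is even, we have $V'<0$ and $V''=W<0$ at the first zero after $z_1$, so $V$ enters $\cC$.
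\end{proof}

For large $c$, the solution stays near the bottom of the potential well in \eqref{sys}. The next lemma makes this precise.

\begin{lemma}\label{trap}
There is an open, forward invariant set $\cT$ of states $(z,V,V',V'')$, on which $V>0$, with the following properties.
\begin{itemize}
\item[(i)] If $c$ is large, $V_c$ lies in $\cT$ for all $z$.
\item[(ii)] Consider a sequence of states with $z\to+\infty$, $V>0$, $f'(V)\geq2z$, $V'=o(z^{1/2}V)$, and $V''=o(zV)$. It eventually lies in $\cT$.
\end{itemize}
\end{lemma}

\begin{proof}
We consider the states for which there is $b>0$ with
\[
f(b)-zb=W,\qquad q:=f'(b)-z>0.
\]
Such a $b$ is unique and depends smoothly on $(z,W)$. Define
\[
m=\frac{f'(b)}q,\quad d=\frac{\alpha b}q,\quad Y=V-b,\quad Y_1=V'-d,\quad\delta=\frac{|Y|}b,\quad\gamma=\frac12-\alpha+m,
\]
and $\Theta(Y)=f(b+Y)-f(b)-f'(b)Y$. From \eqref{sys},
\[
qb'=\alpha b-(1-\alpha)Y,\qquad Y'=Y_1+\frac{1-\alpha}qY,\qquad Y_1'=-qY-\Theta(Y)-d'.
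\]
Assume for the moment that $m\leq3$, $\delta$ is small, and $q$ is large. All implicit constants below depend only on $k$. Since $\alpha k=2$, we have $d\,\Theta(Y)=mY^2(1+O(\delta))$, $d'=O(bq^{-2})$, and
\begin{equation}\label{slow}
q\frac{b'}b=\alpha+O(\delta),\qquad q'=2m-1+O(\delta),\qquad q\frac{m'}m=3-2m+O(\delta).
\end{equation}

The energy of the oscillation about $b$ is
\[
I=\frac12Y_1^2+\frac q2Y^2+\int_0^Y\Theta=H-\Big(F(b)-\frac z2b^2-Wb\Big)-dV'+\frac{d^2}2.
\]
Differentiating the second expression gives
\[
I'=\Big(\frac12-\alpha\Big)Y^2+d\,\Theta(Y)-d'Y_1=\gamma Y^2+O\big(\delta Y^2+bq^{-2}|Y_1|\big).
\]
Also
\[
(YY_1)'=Y_1^2-qY^2+O\big(\delta qY^2+q^{-1}|YY_1|+bq^{-2}|Y|\big).
\]
Hence $\tilde I=I+\gamma YY_1/(2q)$ satisfies $\tilde I\approx Y_1^2+qY^2$ and
\[
q\tilde I'=\big(\gamma+O(\delta+q^{-3/2})\big)\tilde I+O\big(bq^{-1}\tilde I^{1/2}\big).
\]
Finally put
\[
A=\frac{\tilde I}{qb^2\sqrt m},\qquad D=q^3m\exp(m^{1/4}).
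\]
Then $\delta\lesssim A^{1/2}m^{1/4}$, $q^3\gtrsim D$, and $q^3\sqrt m\gtrsim D$. Using \eqref{slow} we find
\begin{align}
qA'&=\big(-3\alpha+O(\delta+D^{-1/2})\big)A+O\big(D^{-1/2}A^{1/2}\big),\label{Aeq}\\
q\frac{D'}D&=4m+\frac{m^{1/4}}4(3-2m)+O(\delta)\geq m^{1/4}\Big(\frac14-CA^{1/2}\Big).\label{Deq}
\end{align}

Choose $\delta_0$ small, then $A_0\ll\delta_0^2$, then $D_0\gg A_0^{-1}$, and let
\[
\cT=\{m<3,\ \delta<\delta_0,\ A<A_0,\ D>D_0\}.
\]
A solution cannot leave $\cT$ through $\delta=\delta_0$, because $\delta\lesssim A_0^{1/2}$. It cannot leave through $m=3$, $A=A_0$, or $D=D_0$, by \eqref{slow}, \eqref{Aeq}, and \eqref{Deq} respectively. Moreover $q$ stays bounded below and $(\log b)'$ stays bounded, so $b$ remains defined. Thus $\cT$ is forward invariant.

For $V_c$, as $z\to-\infty$, we have $\delta=O(|z|^{-3})$, $Y_1=O(b/|z|)$, $q\sim|z|$, and $m\sim pc^k|z|^{-3}$. So $A\to0$ and $D\to pc^k$, which proves (i).

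In (ii) we have $f'(V)-z\geq\max(z,f'(V)/2)$. Hence $b$ exists and $b=V(1+o(1))$. It follows that $1<m\leq2+o(1)$, $D\to\infty$, and $A\to0$.
\end{proof}

The last lemma turns the loss of a zero at infinity into a bounded solution.

\begin{lemma}\label{escape}
Let $Z\geq1$, and let $V^c$, $c_0<c\leq c_*$, be solutions of \eqref{ode} whose data at $Z$ depend continuously on $c$. Assume that $V^{c_*}$ exists and is positive on $[Z,\infty)$. Assume also that, for $c<c_*$, $V^c(Z)>0$ and $V^c$ has a first zero $\zeta(c)>Z$, which is simple. Then $V^{c_*}$ is bounded on $[Z,\infty)$.
\end{lemma}

\begin{proof}
The function $\zeta$ is continuous and tends to $\zeta(c_*):=\infty$. No $V^c$ with $c<c_*$ meets $\cT$ on $[Z,\zeta(c))$, since it vanishes later. As $\cT$ is open, neither does $V^{c_*}$. Below $V=V^c$, with $c\leq c_*$ close to $c_*$, and all constants are uniform in $c$.

\emph{Step 1: a bound on $W$.} Where $V>0$, write $\theta=f'(V)/z$. Then
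\[
zV-f(V)=z^{p/k}\omega(\theta),\qquad \omega(\theta)=\Big(\frac\theta p\Big)^{1/k}\Big(1-\frac\theta p\Big).
\]
The function $\omega$ increases on $[0,1]$ and decreases on $[1,\infty)$. Let $\theta_0\in(0,1)$ satisfy $\omega(\theta_0)=\omega(2)$. Maximizing in $V$ gives
\[
-W+2zV+V''=3zV-f(V)\leq\frac{3\,\omega(3)}{1-\alpha}z^{p/k}.
\]
Put $\nu=(1-\alpha)/2$, so that $\nu+p/k=3/2$. After multiplication by $z^{\nu-1}$, the first two terms on the left equal $-(z^\nu W)'/\nu$. Integrate over $[Z,z_1]$, where $z_1<\zeta(c)$ and $V'(z_1)\geq0$. Two integrations by parts give
\[
\int_Z^{z_1}z^{\nu-1}V''=\Big[z^{\nu-1}V'+(1-\nu)z^{\nu-2}V\Big]_Z^{z_1}+(1-\nu)(2-\nu)\int_Z^{z_1}z^{\nu-3}V\geq-C.
\]
We conclude that $-W(z_1)\leq\omega(3)z_1^{p/k}+C$. Since $\omega(3)<\omega(2)$, this proves the following alternative for large $z_1$:
\begin{equation}\label{alt}
V'(z_1)\geq0\ \text{ and }\ |V''(z_1)|\leq1\quad\Longrightarrow\quad\theta(z_1)<\theta_0\ \text{ or }\ \theta(z_1)>2.
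\end{equation}

\emph{Step 2: critical points far out are nondegenerate.} Suppose $V'(z_1)=V''(z_1)=0$ with $z_1<\zeta(c)$ large. The case $\theta(z_1)>2$ is excluded by Lemma \ref{trap}(ii), so $\theta(z_1)<\theta_0$. Let $L=2+4/\alpha$ and $v(\tau)=V(z_1-\tau)$, which is positive on $[0,L]$. We have $z>f'(V)$ on $[z_1-L,z_1]$ as long as $v\leq v(0)$. So \eqref{third} shows that $v$ is decreasing and concave on $[0,L]$, with $v'''\leq-\alpha v$.

If $v(1)<v(0)/2$, concavity gives a zero of $v$ in $[0,2]$. Otherwise $v'(1)\leq-\alpha v(0)/4$, and $v$ has a zero in $[0,1+4/\alpha]$. Both are contradictions.

Choose $Z_1$ so large that Step 2 applies beyond it, and with $(V^{c_*})'(Z_1)\neq0$. For $c<c_*$ close to $c_*$, the zeros of $(V^c)'$ in $[Z_1,\zeta(c)]$ are simple and avoid the endpoints. Their number is therefore independent of $c$. Simple zeros persist under perturbation, so $V^{c_*}$ has finitely many critical points in $[Z_1,\infty)$. It is thus eventually monotone.

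\emph{Step 3: $V=V^{c_*}$ is not eventually increasing.} Suppose it is. Then $V$ is bounded below by a positive constant, and $W<0$ for large $z$.

First, $V^k\leq4z$ for large $z$. Indeed, if this fails at a large $z_1$, then $V''\leq-f(V)/2$ on $[z_1,2z_1]$. Hence $V'(z)\geq V'(z+1)+f(V(z))/2\geq f(V(z))/2$ on $[z_1,2z_1-1]$, and $V$ blows up there.

So for each large $n$ there is a unit interval $J\subset[n,2n]$ on which $V$ varies by $O(n^{1/k-1})$. By \eqref{sys}, $V''=O(n^{1+1/k})$ on $J$, and interpolation gives $V'=O(n^{1/k})$ on $J$. Taking a second difference, we find $z_1\in J$ with $V''(z_1)=O(n^{1/k-1})$.

We apply \eqref{alt} at $z_1$. The case $\theta(z_1)>2$ is again excluded by Lemma \ref{trap}(ii). If $\theta(z_1)<\theta_0$, then $f'(V)\leq z$ on $[\theta_0z_1,z_1]$. By \eqref{third}, $V'''\geq\alpha V\gtrsim1$ on that interval. A third difference then gives $V(z_1)\gtrsim n^3$, a contradiction.

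Hence $V^{c_*}$ is eventually decreasing, and so it is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
By Lemma \ref{symbol} it suffices to find a global bounded $V_c$. Assume that there is none. By Lemma \ref{basic}(iii), $H$ becomes positive along every $V_c$. Fix $c_1$ such that $V_{c_1}$ lies in $\cT$; in particular $V_{c_1}>0$.

\emph{The case of odd $p$.} All the $V_c$ are global. The functions $V_c/c$ and $H/c^2$ extend continuously to $c=0$, where $H/c^2$ also becomes positive. By compactness there is $Z\geq1$ with $H(Z)/c^2>0$ for all $c\in[0,c_1]$. On $[0,c_1]\times[Z,\infty)$ the vector $(V_c,V_c')/c$ does not vanish. It is therefore a positive multiple of $(\sin\varphi,\cos\varphi)$ for a continuous function $\varphi(c,z)$. At a zero of $V_c$ we have $\p_z\varphi=1$, so multiples of $\pi$ are only crossed upward.

Choose an integer $n$ with $n\pi>\max_c\varphi(c,Z)$ and $n\pi>\sup_z\varphi(c_1,z)$. Let $\mathcal O$ be the set of $c\in(0,c_1]$ for which $\varphi(c,\cdot)$ reaches $n\pi$. It is open, it omits $c_1$, and by Lemma \ref{small} it contains all small $c$. Put
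\[
c_*=\sup\{c:(0,c)\subset\mathcal O\}.
\]
Then $c_*\notin\mathcal O$, so $V_{c_*}$ has finitely many zeros in $[Z,\infty)$ and a fixed sign on some $[Z',\infty)$. For $c<c_*$ close to $c_*$, the angle reaches $n\pi$ only after $Z'$, so $V_c$ has a first zero beyond $Z'$. Lemma \ref{escape}, applied to $V_c$ or to $-V_c$, shows that $V_{c_*}$ is bounded. This is a contradiction.

\emph{The case of even $p$.} Now let $\mathcal O$ be the set of $c\in(0,c_1]$ for which $V_c$ enters $\cC$. Again it is open, omits $c_1$, and contains all small $c$. Define $c_*$ as before. Then $V_{c_*}$ never enters $\cC$ and is global. Choose $Z\geq1$ with $H(Z)>0$ and $V_{c_*}(Z)\neq0$.

For $c<c_*$ close to $c_*$, the zeros of $V_c$ beyond $Z$ are simple, and there are none after $V_c$ enters $\cC$. Their number is thus finite and independent of $c$. So $V_{c_*}$ has finitely many zeros beyond $Z$, and a fixed sign on some $[Z',\infty)$. If that sign is negative, $V_{c_*}$ is bounded by Lemma \ref{basic}(ii). If it is positive, the nearby $V_c$ with $c<c_*$ must vanish beyond $Z'$ in order to enter $\cC$. Then $V_{c_*}$ is bounded by Lemma \ref{escape}. Either way we reach a contradiction.
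\end{proof}

\section{The approximate solution}\label{secapprox}

Fix $V$ as in Theorem \ref{profile}, and $h$, $K$, $\sigma$ as in Theorem \ref{main}. We first straighten the graph by setting
\begin{equation}\label{change}
X=\frac{x-h(y)}{\sigma(y)},\qquad u(t,x,y)=\sigma(y)^{1/k}w(t,X,y).
\end{equation}
In these variables $\p_yu=\sigma^{1/k}(\mathcal B+\cD)w$, where
\[
\mathcal B=-\frac{h'}\sigma\p_X,\qquad\cD=\p_y+\frac{\sigma'}\sigma\Big(\frac1k-X\p_X\Big).
\]
Since $\sigma^3=1+h'^2$, we obtain $u_t+\p_x\Delta u+\p_xf(u)=\sigma^{1/k}\cN(w)$ with
\[
\cN(w)=w_t+w_{XXX}+\p_Xf(w)+\cR w,\qquad\cR=\sigma^{-1}\p_X(\mathcal B\cD+\cD\mathcal B+\cD^2).
\]

Take a smooth $g\geq0$ whose zero set is $K$ and which equals $1$ for large $|y|$. Let $T=e^{-1/g}$, with $T=0$ on $K$. Then $T$ is smooth, it vanishes to infinite order on $K$, and
\begin{equation}\label{flat}
|T^{(l)}|\leq C_{l,\eps}T^{1-\eps}\qquad\text{for all }l\geq0,\ \eps\in(0,1).
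\end{equation}
For $t\leq0$ put
\[
s=T(y)-t,\qquad\lambda=(3s)^{1/3},\qquad z=-\frac X\lambda,\qquad r=(X^6+\lambda^6)^{1/6}.
\]
Note that $r\approx\lambda(1+|z|)$ and $T+|t|\lesssim r^3$. Also, $r$ vanishes exactly when $t=0$, $X=0$, and $y\in K$.

The leading term is $w_0=\lambda^{-\alpha}V(z)$. As a function of $(s,X)$ it satisfies, by \eqref{ode},
\begin{equation}\label{w0}
\p_sw_0=\p_X^3w_0+\p_Xf(w_0),\qquad|\p_s^j\p_X^iw_0|\lesssim r^{-\alpha-3j-i}.
\end{equation}
The bound holds for $j=0$ because $V\in S^{-\alpha}$, and then for all $j$ by the equation. The linearization at $w_0$ is
\[
\cL=-\p_s+\p_X^3+\p_X\big(f'(w_0)\,\cdot\,\big).
\]
With $a=f'(V)\in S^{-2}$, it satisfies
\begin{equation}\label{LA}
\cL\big(\lambda^\beta\Phi(z)\big)=\lambda^{\beta-3}(\cA-\beta)\Phi.
\end{equation}

For $\beta\in\R$, let $\cH^\beta$ be the space of real functions of $s>0$ and $X\in\R$ that are finite sums
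\[
\phi=\sum_l\lambda^\beta(\log\lambda)^l\Phi_l(z),\qquad\Phi_l\in C^\infty(\R),
\]
and that satisfy, for all $i,j\geq0$,
\begin{equation}\label{Hclass}
|\p_s^j\p_X^i\phi|\leq C_{ij}\,r^{\beta-3j-i}(1+|\log r|)^{C_{ij}}.
\end{equation}
Evaluating \eqref{Hclass} at finitely many values of $\lambda$ shows that $\Phi_l\in S^{\beta+1}$. It also follows from \eqref{Hclass} that $\phi$ extends smoothly to $s=0$, $X\neq0$. Clearly $w_0\in\cH^{-\alpha}$ and $\cH^\beta\cH^{\beta'}\subset\cH^{\beta+\beta'}$. The operators $\p_s$, $\p_X$, and $X\p_X$ lower the index by $3$, $1$, and $0$.

\begin{lemma}\label{solve}
For every $\beta_0\in\R$ and $\psi\in\cH^{\beta_0-3}$ there is $\phi\in\cH^{\beta_0}$ with $\cL\phi=\psi$.
\end{lemma}

\begin{proof}
For each term $\lambda^{\beta_0-3}(\log\lambda)^lG(z)$ of $\psi$, take $\Phi_\beta$ from Proposition \ref{resolvent} and form
\[
\operatorname{Re}\,\frac{l!}{2\pi i}\oint\frac{\lambda^\beta\Phi_\beta(z)}{(\beta-\beta_0)^{l+1}}\,d\beta,
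\]
where the integral is over a small circle around $\beta_0$. Let $\phi$ be the sum of these functions. By \eqref{LA} and Cauchy's formula, $\cL\phi=\psi$. Since $\Phi_\beta$ has at most a pole at $\beta_0$, $\phi$ has the required form, with profiles in $S^{\beta_0+1/2}$. Thus, for some $L$,
\begin{equation}\label{rough}
|\p_X^i\phi|\lesssim r^{\beta_0-i}(r/\lambda)^{1/2}(1+|\log\lambda|)^L.
\end{equation}
This is \eqref{Hclass} for $j=0$ in the region $\lambda\geq|X|$.

In the region $\lambda<|X|$ we use the equation $\p_s\phi=\p_X^3\phi+\p_X(f'(w_0)\phi)-\psi$. Together with \eqref{rough} it gives, for some $L'$,
\[
|\p_s\p_X^i\phi|\lesssim|X|^{\beta_0-3-i}(|X|/\lambda)^{1/2}\big(1+|\log\lambda|+|\log|X||\big)^{L'}.
\]
The right side is integrable at $s=0$. Integrating from $s$ to $|X|^3/3$ yields \eqref{Hclass} for $j=0$ in this region too. The bounds for $j\geq1$ follow from the equation by induction.
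\end{proof}

We now restore the variable $y$. For an integer $n\geq0$, let $\cP_n$ be the set of smooth functions $A(y)$ all of whose derivatives, including $A$ itself, are locally $O(T^{n-\eps})$ for every $\eps\in(0,1)$. So $\cP_0=C^\infty(\R)$ and $\cP_n\cP_{n'}\subset\cP_{n+n'}$, and $T'\in\cP_1$ by \eqref{flat}. Let $\cG^\mu$ be the span of the functions
\[
A(y)\,\phi(T(y)-t,X),\qquad A\in\cP_n,\quad\phi\in\cH^{\mu-3n},\quad n\geq0.
\]
Then $\cG^\mu\cG^{\mu'}\subset\cG^{\mu+\mu'}$. The essential point is that $\p_y$ preserves $\cG^\mu$, because
\[
\p_y(A\phi)=A'\phi+AT'\p_s\phi.
\]
Hence $\cD$ preserves $\cG^\mu$, and $\cR$ maps $\cG^\mu$ to $\cG^{\mu-2}$. This is one order better than $\cL$. By Lemma \ref{solve}, $\cL$ maps $\cG^\mu$ onto $\cG^{\mu-3}$.

Since $T\lesssim r^3$, every $w\in\cG^\mu$ satisfies, on bounded sets,
\begin{equation}\label{Fclass}
|\p_t^j\p_X^i\p_y^lw|\lesssim r^{\mu-3j-i-\eps}\qquad\text{for all }i,j,l\geq0,\ \eps>0.
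\end{equation}
Let $\cF^\mu$ be the space of all smooth functions on $([-1,0]\times\R^2)\setminus\{r=0\}$ that satisfy \eqref{Fclass} and vanish for $(X,y)$ outside a compact set. Put $\cF^\infty=\bigcap_\mu\cF^\mu$. Elements of $\cF^\infty$ extend smoothly to $[-1,0]\times\R^2$. If $\mu\geq-\alpha$, then
\begin{equation}\label{diff}
\cN(w+v)-\cN(w)\in\cF^{\mu-3}\qquad\text{for }w\in\cF^{-\alpha},\ v\in\cF^\mu.
\end{equation}
Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Note that $\{r\leq1\}$ is bounded.

\begin{proposition}\label{approx}
There is $w\in\chi(2r)w_0+\cF^{1-\alpha}$ such that $\|\cN(w)(t)\|_{H^n}\lesssim|t|^M$ on $[-1,0)$ for all $n$ and $M$.
\end{proposition}

\begin{proof}
\emph{Step 1: a formal solution.} We define $w_n\in\cG^{n-\alpha}$, $n\geq1$, recursively by
\[
\cL w_n=-\cR w_{n-1}-\p_X\sum_{\substack{n_1+\dots+n_p=n\\ n_1,\dots,n_p<n}}w_{n_1}\cdots w_{n_p}.
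\]
This is possible because $p\alpha=\alpha+2$, so that the right side lies in $\cG^{n-\alpha-3}$. By construction and \eqref{w0},
\begin{equation}\label{partial}
\cN\Big(\chi(2r)\sum_{n<N}w_n\Big)\in\cF^{N-\alpha-3}\qquad\text{for all }N\geq1.
\end{equation}

\emph{Step 2: summation.} Since $r^6=X^6+9s^2\in\cG^6$, the cutoffs $\chi(r/\eta)$ satisfy \eqref{Fclass} with $\mu=0$, uniformly in $\eta\in(0,1/2]$. We can therefore choose $\eta_0=1/2$ and $\eta_n\downarrow0$ such that, for $n\geq1$,
\[
\big|\p_t^j\p_X^i\p_y^l\big(\chi(r/\eta_n)w_n\big)\big|\leq2^{-n}r^{n-1-\alpha-3j-i}\qquad\text{whenever }i+j+l\leq n.
\]
Then $w^\sharp=\sum_n\chi(r/\eta_n)w_n$ differs from $\chi(2r)\sum_{n<N}w_n$ by an element of $\cF^{N-\alpha}$, for every $N$. By \eqref{diff} and \eqref{partial}, $\cN(w^\sharp)\in\cF^\infty$.

\emph{Step 3: flatness at $t=0$.} We construct $v_1,v_2,\ldots\in C_c^\infty(\R^2)$, lying in $\cF^\infty$ as functions independent of $t$, such that
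\[
\cN\Big(w^\sharp+\sum_{j\leq J}t^jv_j\Big)=O(t^J)\qquad\text{locally away from }\{r=0\}.
\]
For $J=0$ there is nothing to do. Given $v_1,\dots,v_J$, the left side lies in $\cF^\infty$ by \eqref{diff}. Let $g_J(X,y)$ be its $J$-th Taylor coefficient at $t=0$. Since $r$ is smallest at $t=0$, we have $g_J\in\cF^\infty$. Adding $t^{J+1}v_{J+1}$ changes the left side by $(J+1)t^Jv_{J+1}+O(t^{J+1})$. So we take $v_{J+1}=-g_J/(J+1)$.

All the $v_j$ are supported in the spatial support of $w^\sharp$. Borel's lemma gives a smooth $v$, supported there as well, with Taylor series $\sum t^jv_j$ at $t=0$. Taylor's formula and $|t|\lesssim r^3$ show that $v\in\cF^\infty$.

Let $w=w^\sharp+v$. Then $\cN(w)\in\cF^\infty$ is smooth on $[-1,0]\times\R^2$ and compactly supported. All its derivatives vanish at $t=0$, which gives the stated bound.
\end{proof}

\section{Blow-up: Proof of Theorem \ref{main}}\label{secexact}

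Let $\tilde u_1$ be the function that corresponds, under \eqref{change}, to the $w$ of Proposition \ref{approx}. To adjust the energy, take any $\psi\in C_c^\infty(\R^2)$ whose support is disjoint from the spatial support of $\tilde u_1$. Step 3 above can also be started from $\psi$. It gives a smooth $\tilde u_2$, supported in $\operatorname{supp}\psi$, with $\tilde u_2(0)=\psi$ and with an error that vanishes to infinite order at $t=0$.

Put $\tilde u=\tilde u_1+\tilde u_2$, $\ell=|t|^{1/3}$, and $R=\tilde u_t+\p_x\Delta\tilde u+\p_xf(\tilde u)$. The two supports are disjoint, so
\begin{equation}\label{Rbound}
\|R(t)\|_{H^n}\lesssim|t|^M\qquad\text{for all }n,M.
\end{equation}
By \eqref{w0} and \eqref{Fclass}, every spatial derivative satisfies
\begin{equation}\label{ubound}
|\p^\gamma\tilde u|\lesssim r^{-\alpha-|\gamma|}\lesssim\ell^{-\alpha-|\gamma|}.
\end{equation}
There is no loss of $\eps$ here. The $X$-derivatives of $w_0$ obey \eqref{w0} exactly, and in all other terms a full power of $r$ is available to absorb the loss.

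We use the classical local theory given by the energy method. Data in $H^\infty(\R^2)$ have a unique smooth solution, in both time directions, and it persists while its $W^{1,\infty}$ norm is bounded. Let $t_m=-1/m$, and let $u_m$ be the solution with $u_m(t_m)=\tilde u(t_m)$. For $t\leq t_m$, the difference $v=u_m-\tilde u$ solves
\[
v_t+\p_x\Delta v+\p_x\big(f'(\tilde u)v\big)+\p_x\sum_{j=2}^p\binom pj\tilde u^{p-j}v^j=-R.
\]
For $n\geq3$ define
\[
\cE_n(t)=\sum_{|\gamma|\leq n}\ell^{2|\gamma|}\|\p^\gamma v(t)\|_{L^2}^2.
\]

\begin{lemma}\label{energy}
There are constants $C_n$, independent of $m$, such that whenever $\|v\|_{W^{1,\infty}}\leq1$,
\[
|\cE_n'|\leq\frac{C_n}{|t|}\Big(1+|t|^{-C_n}\|v\|_{W^{1,\infty}}\Big)\cE_n+C_n|t|\,\|R\|_{H^n}^2.
\]
\end{lemma}

\begin{proof}
The dispersive term is skew-adjoint and does not contribute. Differentiating the weights costs $C\cE_n/|t|$, and the term $R$ is handled by the Cauchy-Schwarz inequality.

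For the linear term, \eqref{ubound} gives $|\p^{\gamma'}f'(\tilde u)|\lesssim\ell^{-2-|\gamma'|}$. Expand by the Leibniz rule and integrate by parts in the term with $|\gamma|+1$ derivatives on $v$. In every remaining term at least one derivative falls on $f'(\tilde u)$. Hence
\[
\ell^{2|\gamma|}\Big|\int\p^\gamma v\,\p^\gamma\p_x\big(f'(\tilde u)v\big)\Big|\lesssim\ell^{-3}\cE_n.
\]

For $j\geq2$ and $b=\tilde u^{p-j}$, write $\p_x(bv^j)=jbv^{j-1}v_x+b_xv^j$. The same integration by parts and the standard tame product and commutator estimates give
\[
\Big|\int\p^\gamma v\,\p^\gamma\p_x(bv^j)\Big|\lesssim\|b\|_{W^{n+1,\infty}}\|v\|_{W^{1,\infty}}\|v\|_{H^n}^2.
\]
Both $\|b\|_{W^{n+1,\infty}}$ and $\|v\|_{H^n}^2/\cE_n$ are bounded by a negative power of $|t|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Suppose that $\|v\|_{W^{1,\infty}}\leq|t|^{C_3}$ on $[t_1,t_m]$ for some $t_1\geq-1$. Since $v(t_m)=0$, Lemma \ref{energy}, Gronwall's inequality, and \eqref{Rbound} give, on that interval,
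\[
\cE_3(t)\lesssim\int_t^{t_m}\Big(\frac{|t|}{|t'|}\Big)^{2C_3}|t'|\,\|R(t')\|_{H^3}^2\,dt'\leq C_M|t|^M
\]
for every $M$, with $C_M$ independent of $m$ and $t_1$. As $H^3\subset W^{1,\infty}$, this improves our assumption when $|t|\leq t_0$, for some $t_0>0$ independent of $m$. By continuity, $u_m$ exists on $[-t_0,t_m]$ and $\|v\|_{W^{1,\infty}}\lesssim|t|^M$ there for every $M$. The same Gronwall argument now applies for each $n$ and gives
\[
\|u_m(t)-\tilde u(t)\|_{H^n}\leq C_{n,M}|t|^M\qquad\text{on }[-t_0,t_m].
\]

The equation bounds $\p_tu_m$ as well. By the Arzel\`a-Ascoli theorem, a subsequence converges in $C^\infty_{\rm loc}(\R^2)$, locally uniformly in $t\in[-t_0,0)$. The limit $u$ solves the gZK equation and satisfies
\begin{equation}\label{close}
\|u(t)-\tilde u(t)\|_{H^n}\leq C_{n,M}|t|^M\qquad\text{for all }n,M.
\end{equation}
In particular $u$ and $u_t$ are locally bounded in time in every $H^n$, so $u\in C([-t_0,0);H^\infty)$.

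\emph{The singularity.} The function $\tilde u$ is smooth up to $t=0$ away from $\Sigma$, so \eqref{close} gives the convergence there. Near $\Sigma$ and for small $|t|$, Proposition \ref{approx} and \eqref{close} give
\begin{equation}\label{expansion}
u=\sigma^{1/k}\lambda^{-\alpha}V(z)+O(r^{1/2-\alpha}),\qquad
u_x=-\sigma^{1/k-1}\lambda^{-\alpha-1}V'(z)+O(r^{-1/2-\alpha}).
\end{equation}
For $y\in K$ we have $\lambda=(3|t|)^{1/3}$. So (ii) follows, and together with \eqref{ubound} we get $\|u(t)\|_{L^\infty}\approx|t|^{-\alpha/3}$.

Since $r\gtrsim|X|+|t|^{1/3}$ and $\tilde u$ has compact support, \eqref{ubound} and \eqref{close} give
\[
\|\nabla u(t)\|_{L^2}^2\lesssim|t|^{-(2\alpha+1)/3}.
\]
For the lower bound, fix $y_0\in K$ and $\eps>0$. As $T$ is flat at $y_0$, we have $T(y)\leq|t|$ for $|y-y_0|\leq|t|^\eps$ and small $|t|$. For these $y$, $\lambda\approx|t|^{1/3}$. Integrate the square of the second formula in \eqref{expansion} over these $y$ and over a bounded $z$-interval on which $V'\neq0$. This gives
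\[
\|u_x(t)\|_{L^2}^2\gtrsim|t|^{\eps-(2\alpha+1)/3}.
\]
Since $(2\alpha+1)/6=(k+4)/(6k)$, this proves (i).

\emph{The energy.} By \eqref{ubound} and \eqref{close}, $E(u)-E(\tilde u(t))\to0$ as $t\uparrow0$. The choice $\psi=0$ shows that $E(\tilde u_1(t))$ has a finite limit $E_1$. For general $\psi$, disjointness of the supports gives $E(u)=E_1+E(\psi)$.

Let $\psi$ be a distant translate of $A\psi_0(x/L,y/L)$, where $0\not\equiv\psi_0\in C_c^\infty(\R^2)$ is nonnegative and $A,L>0$. Then $E(\psi)=c_1A^2-c_2A^{k+2}L^2$ with $c_1,c_2>0$, and this takes every real value. We choose $A$ and $L$ so that $E(u)=E_0$.
\end{proof}

\end{document}
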